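\documentclass[12pt]{article}
\usepackage[letterpaper,margin=0.85in]{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{A Transcritical Canard and\\ the Dual Derrida--Retaux Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponential decay rate of the Derrida--Retaux recursion for every
subcritical integer-valued initial law. The recursion is written as a discretized
transcritical singularity, and the rate is read off from a canard trajectory which
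is located by one explicit equation. This proves the dual Derrida--Retaux
conjecture with the sharp constant. A blow-up in which the lattice step is a
variable then gives the full asymptotics. For bounded initial laws, among others,
the survival probability is equivalent to an exponential times an explicit power of
time and a non-constant log-periodic factor, and the law conditioned on survival is
asymptotically geometric.
\end{abstract}

\section{Introduction}

We consider the recursion in distribution
\begin{equation}\label{rec}
X_{n+1}=\bigl(X_n^{(1)}+\dots+X_n^{(m)}-1\bigr)^+,
\end{equation}
where $m\ge2$ is an integer, $X_0$ takes values in $\{0,1,2,\dots\}$ and the
$X_n^{(i)}$ are independent copies of $X_n$. For the generating functions
$G_n(s)=\EE\, s^{X_n}$ it reads
\begin{equation}\label{recG}
G_{n+1}(s)=\frac1s\,G_n(s)^m+\Bigl(1-\frac1s\Bigr)q_n^m,\qquad q_n=\PP(X_n=0).
\end{equation}
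This map was introduced by Collet, Eckmann, Glaser and Martin~\cite{CEGM} for a spin
glass, and by Derrida and Retaux~\cite{DR} as a model of depinning under strong
disorder; see~\cite{DS} for a survey. If $X_0$ equals a given variable $Y\ge1$ with
probability $p$ and vanishes otherwise, there is a phase transition at an explicit
value $p_c$. Above $p_c$ the \emph{free energy} $F_\infty=\lim m^{-n}\EE X_n$ is
positive, and below $p_c$ the variables $X_n$ tend to zero.

Derrida and Retaux conjectured that $\log(1/F_\infty)$ is asymptotic to a multiple of
$(p-p_c)^{-1/2}$ as $p\downarrow p_c$, and the exponent was confirmed
in~\cite{CDDHLS}. Our subject is the other side of the transition. Chen, Hu and
Shi~\cite{CHS24} proposed a \emph{dual conjecture} for $p\uparrow p_c$, and proved that
the \emph{survival probability} $\PP(X_n>0)$ decays exponentially at a rate
$(p_c-p)^{1/2+o(1)}$. The sharp form of the dual conjecture says that the rate exists
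and is asymptotic to a multiple of $(p_c-p)^{1/2}$. To our knowledge this has remained
open, and the rate has not been computed for any non-trivial initial law. Precise
asymptotics are available for modified recursions, in continuous time or with
geometric offspring, which preserve a two-parameter family of
laws~\cite{HMP,LZ,AHM}.

In this paper, we approach the problem through fast-slow maps. For $m=2$, the
variables $x=G_n(s)/s-1/2$ and $y=1/s-1/2$ turn~\eqref{recG} into
\begin{equation}\label{euler}
x\mapsto x+x^2-y^2-(1-q_n^2)\bigl(\tfrac14-y^2\bigr).
\end{equation}
This is an Euler step of size one for the normal form of a \emph{transcritical
singularity}, with an unknown forcing. Engel and Kuehn~\cite{EK} studied such Euler
maps, extending work of Krupa and Szmolyan~\cite{KS} on flows. They showed that
trajectories either settle on an attracting branch or jump away. The two cases are
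separated by a \emph{canard}, which follows the repelling branch. Their theorem does
not apply to~\eqref{euler}, but two ideas of our proof have parallels in theirs. One is to compare
individual trajectories directly with the canard. The other is to carry the step size
as a variable of a blow-up and to follow trajectories from chart to chart.

The first idea succeeds because~\eqref{euler} is even in $y$, whatever the forcing may
be. It leads to Theorem~\ref{thm:rate}, which gives the rate in the whole subcritical
phase and settles the sharp dual conjecture. The second idea leads to
Theorem~\ref{thm:exact}, which gives the survival probability up to a factor $1+o(1)$.
The answer contains a power of $n$ and a log-periodic factor. Both are absent from the
exponential solutions of the continuum equation.

The paper is organized as follows. Section~\ref{sec:known} recalls the phase
transition and its continuous-time analogue. The results are stated at the beginning
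of Section~\ref{sec:main}. We locate the canard in Section~\ref{sec:canard} and set up
the blow-up in Section~\ref{sec:blow}. Sections~\ref{sec:K1} and~\ref{sec:K2} treat the
\emph{scaling chart} and the \emph{exit chart}, and Section~\ref{sec:transport} carries
the resulting local limit theorem down to bounded values of $X_n$. The proofs are
completed in Section~\ref{sec:proof}, and Section~\ref{sec:outlook} lists what remains
open.

\section{The phase transition and its continuous-time analogue}\label{sec:known}

\subsection{Known results near the critical point}

We always assume that $\PP(X_0\ge2)>0$ and $\EE(X_0m^{X_0})<\infty$, and we write
\[
\delta_n=\EE\bigl[((m-1)X_n-1)\,m^{X_n}\bigr].
\]
By~\cite{CEGM} (see also~\cite[Theorem 1]{CDHLS}), $F_\infty>0$ if and only if
$\delta_0>0$. The law of $X_0$ is called \emph{subcritical} if $\delta_0<0$. For the
family
\begin{equation}\label{family}
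\PP(X_0=0)=1-p,\qquad \PP(X_0=k)=p\,\PP(Y=k)\quad(k\ge1),
\end{equation}
where $Y\ge1$ is integer-valued, we have
\[
\delta_0=\frac{p}{p_c}-1,\qquad \frac1{p_c}=1+\EE\bigl[((m-1)Y-1)\,m^{Y}\bigr].
\]
Suppose that $\EE\,t^Y<\infty$ for some $t>m$. At $p=p_c$ the survival probability is
then $n^{-2+o(1)}$~\cite{CHS22}. Below $p_c$, the best result known to us is the
following one, which we do not use.

\begin{theorem}[Chen, Hu and Shi~\cite{CHS24}]\label{thm:CHS}
Let $\EE\,t^Y<\infty$ for some $t>m$. Then the upper and lower limits of
$-\frac1n\log\EE X_n$ and of $-\frac1n\log\PP(X_n>0)$ as $n\to\infty$ are all of the
form $(p_c-p)^{1/2+o(1)}$, where $o(1)\to0$ as $p\uparrow p_c$.
\end{theorem}

\subsection{The Riccati equation}

This subsection serves only as orientation. For $m=2$, the continuum model
of~\cite{DR,CDDS} replaces $2^k\PP(X_n=k)$ by a solution of
$\partial_tf=\partial_kf+\frac12f*f$ on $k>0$. The transform
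$x=y+\frac12\int_0^\infty\rme^{-2yk}f(t,k)\,\rmd k$ satisfies
\[
\dot x=x^2-y^2-\tfrac12f(t,0),
\]
which is the flow behind~\eqref{euler}. Without forcing, the branch $x=-|y|$ is
attracting and the branch $x=|y|$ is repelling. For each $\kappa>0$ there is the
subcritical solution
\[
f(t,k)=\frac{\kappa^2}{\sinh^2(\kappa t/2)}\,\rme^{-\kappa k\coth(\kappa t/2)},
\qquad f(t,0)\sim4\kappa^2\rme^{-\kappa t}.
\]
For this solution $x$ tends to the attracting branch if $-\kappa/2<y<0$, and to the
repelling branch if $y=-\kappa/2$. The decay rate is thus the position of a canard. We
will see that this remains true in discrete time. One difference matters, however.
The multipliers of the flow on the two branches are reciprocal, whereas those
of~\eqref{euler} are $1\pm2|y|$. This mismatch produces the power of $n$ in
Theorem~\ref{thm:exact}.

\section{The subcritical phase in discrete time}\label{sec:main}

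From now on $\delta_0<0$, and $R\in[m,\infty]$ is the radius of convergence of $G_0$.
Put
\[
b=\frac1{m-1},\qquad U(s)=s^{-b}\Bigl(1-\frac1s\Bigr).
\]
Since $U'(s)=b(m-s)s^{-b-2}$ and $U(1)=U(\infty)=0$, every $s>m$ has a unique
\emph{reflection} $\hat s\in(1,m)$ with $U(\hat s)=U(s)$. For $m=2$ it is
$\hat s=s/(s-1)$. We define
\begin{equation}\label{sigma}
\Delta(s)=s^{-b}G_0(s)-\hat s^{-b}G_0(\hat s),\qquad
\sigma=\sup\bigl(\{m\}\cup\{s>m:\Delta(s)<0\}\bigr),
\end{equation}
where $\Delta(s)=+\infty$ if $G_0(s)=\infty$. We will see that $\sigma$ is finite, and
that it is the only zero of $\Delta$ if $\sigma<R$. Further, let
\begin{equation}\label{exponents}
\lambda=\frac m\sigma\qquad\text{and, if $\sigma>m$,}\qquad
\mu=\frac m{\hat\sigma},\quad \gamma=\frac{\log(1/\lambda)}{\log\mu}.
\end{equation}

\begin{theorem}\label{thm:rate}
The following assertions hold for every $m\ge2$.
\begin{enumerate}
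\item[(T1)] For every subcritical initial law,
\[
\lim_{n\to\infty}\PP(X_n>0)^{1/n}=\lim_{n\to\infty}(\EE X_n)^{1/n}=\lambda .
\]
\item[(T2)] In the family~\eqref{family}, let $\EE\,t^Y<\infty$ for some $t>m$, and put
$\Lambda=\EE[Y(Y+1)((m-1)Y-1)m^Y]$. Then $\sigma<R$ for $p<p_c$ close to $p_c$, and the
decay rate satisfies
\[
\log\frac1\lambda=\frac1{p_c}\sqrt{\frac6\Lambda}\;(p_c-p)^{1/2}+\mathcal O(p_c-p),
\qquad p\uparrow p_c .
\]
\end{enumerate}
\end{theorem}

The finer behaviour depends on whether $\sigma$ is determined by a canard or by the
tail of $X_0$. The first case includes every subcritical law with $R=\infty$.

\begin{theorem}\label{thm:exact}
Let the law of $X_0$ be subcritical.
\begin{enumerate}
\item[(T3)] Suppose that $\sigma<R$. Then $\gamma>1$, and there is a continuous,
non-constant function $V:(0,\infty)\to(0,\infty)$ with $V(\mu x)=V(x)$ such that
\begin{equation}\label{local}
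\PP(X_n=k)\sim V(n+k)\,(n+k)^{\gamma-1}\lambda^n\sigma^{-k},\qquad n\to\infty,
\end{equation}
uniformly in $1\le k\le k_n$ whenever $k_n=o(\mu^n)$. Moreover,
\begin{equation}\label{survival}
\PP(X_n>0)\sim\frac{V(n)}{\sigma-1}\,n^{\gamma-1}\lambda^n,\qquad
\EE X_n\sim\frac{\sigma}{\sigma-1}\,\PP(X_n>0),
\end{equation}
and $\PP(X_n=k\mid X_n>0)\to(\sigma-1)\sigma^{-k}$ for every $k\ge1$.
\item[(T4)] Suppose that either $R=m$, or $m<R<\infty$ and $\Delta(R)<0$, so that
$\sigma=R$. If the sequence $R^k\PP(X_0=k)$ is regularly varying, then
\[
\PP(X_n=k)\sim\Theta\,m^n\,\PP(X_0=n+k),\qquad
\Theta=\prod_{i\ge0}G_i(R)^{m-1}<\infty,
\]
uniformly in $k\ge1$. For $R=m$ we have $\Theta=1/|\delta_0|$.
\end{enumerate}
\end{theorem}

As an example, take $m=2$ and $Y\equiv2$, so that $p_c=1/5$. Then
$\Delta(s)=(s-\hat s)\bigl(p-(1-p)/(s\hat s)\bigr)$, and for all $0<p<1/5$
\[
\lambda=1-\sqrt{\frac{1-5p}{1-p}},\qquad \mu=1+\sqrt{\frac{1-5p}{1-p}} .
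\]
The rate is asymptotic to $\frac52(p_c-p)^{1/2}$. At $p=1/10$ we get
$\lambda\approx0.2546$ and $\gamma\approx2.456$. Note also that the exponential moment
in (T2) cannot be dropped: if $R=m$, then the rate is zero by (T1).

Below, $C$ denotes positive constants which may depend on $m$ and on the law of $X_0$.

\subsection{Normal form and the canard value}\label{sec:canard}

Since $mb=b+1$, the functions $Z_n(s)=s^{-b}G_n(s)$ satisfy
\begin{equation}\label{normal}
Z_{n+1}(s)=Z_n(s)^m+q_n^m\,U(s).
\end{equation}
The variable $s$ enters only through $U(s)$. Therefore
\begin{equation}\label{reflect}
Z_{n+1}(s)-Z_{n+1}(\hat s)=Z_n(s)^m-Z_n(\hat s)^m,
\end{equation}
and the unknown $q_n$ has disappeared. Eliminating an unknown boundary term by pairing
two values of a variable is familiar from equations with a catalytic variable, see
e.g.~\cite{BMJ}. We have not found~\eqref{reflect} in the literature on~\eqref{rec}, but
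the multiplicative identities for derivatives at $s=m$ in~\cite{CEGM,CDHLS} can be viewed
as its infinitesimal forms. The first of these identities controls the forcing.

\begin{lemma}\label{lem:forcing}
We have $\delta_n=\delta_0\prod_{i<n}G_i(m)^{m-1}$. The series $\sum_n(G_n(m)-1)$ and
$\sum_n(1-q_n)$ converge.
\end{lemma}

\begin{proof}
The left derivative of $Z_n$ at $m$ is $bm^{-b-1}\delta_n$, and $U'(m)=0$.
Differentiating~\eqref{normal} gives $\delta_{n+1}=G_n(m)^{m-1}\delta_n$. In the
definition of $\delta_n$, only the event $X_n=0$ contributes a negative term, so
$\delta_n\ge-1$. Hence $\prod_iG_i(m)^{m-1}\le1/|\delta_0|$. It remains to note that
$0\le1-q_n\le G_n(m)-1$.
\end{proof}

Thus, for $s>m$, the map~\eqref{normal} converges to $z\mapsto z^m+U(s)$. This map has
the attracting fixed point $s^{-b}$, with multiplier $m/s$, and the repelling fixed
point $\hat s^{-b}$, with multiplier $m/\hat s$. Since $1\le G_n(\hat s)\le G_n(m)\to1$,
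the trajectory $Z_n(\hat s)$ tends to the repelling point. It is a canard, and we
compare $Z_n(s)$ with it.

\begin{proposition}\label{prop:tri}
For $s>m$ there are three cases.
\begin{enumerate}
\item[(P1)] If $\Delta(s)<0$, then $G_n(s)-1=\mathcal O((m/s)^n)$.
\item[(P2)] If $\Delta(s)=0$, then $G_n(s)=(s/\hat s)^bG_n(\hat s)\to(s/\hat s)^b>1$.
\item[(P3)] If $\Delta(s)>0$, then $G_n(s)\to\infty$.
\end{enumerate}
The number $\sigma$ is finite, $\Delta<0$ on $(m,\sigma)$ and $\Delta>0$ on
$(\sigma,\infty)$. If $\sigma<R$, then $\sigma>m$ and $\Delta(\sigma)=0$.
\end{proposition}

\begin{proof}
The case $G_0(s)=\infty$ is trivial. Otherwise put $v=s^{-b}$ and $\hat v=\hat s^{-b}$.
By~\eqref{reflect}, the difference $Z_n(s)-Z_n(\hat s)$ keeps the sign of $\Delta(s)$.
This gives (P2). Since $Z_n(\hat s)\ge\hat v$, a positive difference is multiplied in
each step by at least $m\hat v^{m-1}=m/\hat s>1$. This gives (P3).

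For (P1), let $d_n=\min\{Z_n(\hat s)-Z_n(s),\,\hat v-v\}>0$ and
$\phi(d)=\hat v^m-(\hat v-d)^m$. On $[0,\hat v-v]$ the function $\phi$ is increasing and
strictly concave. It fixes both end points, because $v-v^m=U(s)=\hat v-\hat v^m$. The
expression $z^m-(z-d)^m$ increases in $z$ and in $d$ for $0\le d\le z$,
so~\eqref{reflect} implies $d_{n+1}\ge\phi(d_n)$. Hence $d_n\to\hat v-v$ and
$\limsup Z_n(s)\le v$, that is, $G_n(s)\to1$. By~\eqref{recG},
\[
G_{n+1}(s)-1\le\frac{G_n(s)^m-1}{s}\le\frac ms\,G_n(s)^{m-1}\,(G_n(s)-1).
\]
So $G_n(s)-1$ decays geometrically, the product $\prod_nG_n(s)$ converges, and (P1)
follows from the same inequality.

Next, suppose that $\Delta(s_1)\ge0$ and $s>s_1$. For every integer $j\ge1$,
\[
G_n(s)\ge(s/s_1)^j\,\EE\bigl[s_1^{X_n};X_n\ge j\bigr]
\ge(s/s_1)^j\bigl(G_n(s_1)-1-s_1^j(1-q_n)\bigr).
\]
As $\liminf G_n(s_1)>1$ and $q_n\to1$, we get $G_n(s)\to\infty$. By (P1) and (P2) this
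forces $\Delta(s)>0$, which proves the claim on the signs. We have $\sigma<\infty$
because $Z_0(s)\ge s^{2-b}\PP(X_0\ge2)\to\infty$, while $Z_0(\hat s)\le G_0(m)$. Finally,
if $R>m$, then $Z_0$ is smooth near $m$ and $Z_0'(m)<0$. Hence $\Delta<0$ just above $m$,
and $\sigma>m$. If $\sigma<R$, then $\Delta(\sigma)=0$ by continuity.
\end{proof}

A trajectory which jumps away yields a lower bound for the survival probability.

\begin{lemma}\label{lem:lower}
We have $\liminf_n\PP(X_n>0)^{1/n}\ge\lambda$.
\end{lemma}

\begin{proof}
Let $\sigma<s<t$. By (P3) there is $j$ with $G_j(s)>t^m/(1-s/t)$. Comparison with a
geometric series shows that $\PP(X_j=k)>t^{m-k}$ for some $k$, and necessarily $k>m$.
For large $n$ put $N=\lceil n/(k-m)\rceil$, and let $i$ be minimal with $m^i\ge N$.
By~\eqref{rec}, $X_{j+i}$ is at least the sum of $m^i$ independent copies of $X_j$ minus
$1+m+\dots+m^{i-1}\le mN$. Requiring $N$ of these copies to equal $k$, we obtain
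\[
\PP(X_{j+i}\ge n)\ge t^{-(k-m)N}\ge t^{-n-k}.
\]
With $l=n-j-i<n$, the variable $X_n$ is at least the maximum of $m^l$ independent copies
of $X_{j+i}$ minus $l$. Therefore
\[
\PP(X_n>0)\ge1-(1-t^{-n-k})^{m^l}\ge\tfrac12\min\{1,\,m^lt^{-n-k}\}.
\]
Since $l=n-\mathcal O(\log n)$, the lower limit is at least $m/t$. Now let
$t\downarrow\sigma$.
\end{proof}

\subsection{Blow-up transformation}\label{sec:blow}

In Sections~\ref{sec:blow}--\ref{sec:transport} we assume that $\sigma<R$. For $\theta>0$,
\[
m^b\bigl(U(m\rme^{\theta})-U(m\rme^{-\theta})\bigr)
=2\bigl(m^{-1}\sinh(mb\theta)-\sinh(b\theta)\bigr)>0 .
\]
Taking $m\rme^\theta=\sigma$ gives $\hat\sigma>m^2/\sigma$. Hence $\lambda\mu<1$, which
means $\gamma>1$. We fix $\gamma_1\in(1,\gamma)$ and put
$\lambda_1=\mu^{-\gamma_1}\in(\lambda,1)$. By (P1) with $s=m/\lambda_1$, we have
$1-q_n=\mathcal O(\lambda_1^n)$.

We now tilt the law at the canard value. For $k\ge1$ and $\Re\theta\ge0$ let
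\[
a_n(k)=\sigma^k\PP(X_n=k),\qquad
w_n(\theta)=G_n(\sigma\rme^{-\theta})-1=q_n-1+\sum_{k\ge1}a_n(k)\rme^{-k\theta}.
\]
Then~\eqref{recG} becomes
\begin{equation}\label{recw}
w_{n+1}(\theta)=\rme^{\theta}\psi(w_n(\theta))+(1-q_n^m)(\rme^\theta/\sigma-1),
\qquad\psi(w)=\frac{(1+w)^m-1}{\sigma}.
\end{equation}
The polynomial $\psi$ has the fixed points $0$ and $w_*=(\sigma/\hat\sigma)^b-1>0$, with
multipliers $\lambda$ and $\mu$. By (P2),
\begin{equation}\label{disc}
w_n(0)\to w_*,\qquad |w_n(\theta)|\le w_n(0)+2(1-q_n)=w_*+o(1).
\end{equation}
The coefficients of $w,w^2,\dots,w^m$ in $\psi$ are positive. Hence, for $|w|\le w_*$,
\begin{equation}\label{strict}
|\psi(w)|\le w_*,\qquad\text{with equality only if }w=w_* .
\end{equation}

The trajectory with $\theta=0$ stays near $w_*$, while nearby trajectories leave it after
about $\log(1/|\theta|)/\log\mu$ steps. To resolve this we append, as in~\cite{EK}, a
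step size to the phase space. Here it is the step $h=\mu^{-n}$ of the lattice on which
$X_n/\mu^n$ lives, and it evolves by $\tilde h=h/\mu$. We blow up $\{\theta=h=0\}$ and
use the two charts
\[
K_1:\ \theta=h\,\theta_1,\qquad\qquad K_2:\ h=|\theta|\,h_2,
\]
which are related by $h_2=1/|\theta_1|$. For bounded $\theta$, the dynamics are
\begin{align}
K_1:&\quad\tilde w=\rme^{h\theta_1}\psi(w)+\mathcal O(h^{\gamma_1}),&
\tilde\theta_1&=\mu\theta_1,&\tilde h&=h/\mu,\label{K1}\\
K_2:&\quad\tilde w=\rme^{\theta}\psi(w)+\mathcal O(h^{\gamma_1}),&
\tilde\theta&=\theta,&\tilde h_2&=h_2/\mu.\label{K2}
\end{align}

\subsection{Dynamics in the scaling chart $K_1$}\label{sec:K1}

We first determine the direction in which trajectories leave the canard.

\begin{lemma}\label{lem:moments}
We have $-w_n'(0)\sim c\mu^n$ and $w_n''(0)=\mathcal O(\mu^{2n})$, where
\[
c=\sigma^{b+1}\Delta'(\sigma)\prod_{i\ge0}G_i(\hat\sigma)^{m-1}\in(0,\infty).
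\]
\end{lemma}

\begin{proof}
Put $M_n=-w_n'(0)=\sum_kka_n(k)$, $\Delta_n(s)=Z_n(s)-Z_n(\hat s)$ and
$\mu_n=\mu\,G_n(\hat\sigma)^{m-1}$. The product $\prod_n(\mu_n/\mu)$ converges by
Lemma~\ref{lem:forcing}. Differentiating~\eqref{reflect} at $\sigma$ gives
$\Delta_{n+1}'(\sigma)=\mu_n\Delta_n'(\sigma)$. The sequences $G_n(\sigma)$ and
$Z_n'(\hat\sigma)$ are bounded, the latter because $\hat\sigma<m$ and $G_n(m)$ is
bounded. Hence
\[
M_n=\sigma^{b+1}\Delta'(\sigma)\prod_{i<n}\mu_i+\mathcal O(1).
\]
Now $\sum_ka_n(k)\to w_*>0$, while $a_n(k)\to0$ for each $k$. So $M_n\to\infty$, which
forces $\Delta'(\sigma)>0$. Finally, $\psi'(w_n(0))=\mu_n$ by (P2), and~\eqref{recw}
gives $w_{n+1}''(0)=\mu_nw_n''(0)+\mathcal O(1+M_n^2)$. The second claim follows.
\end{proof}

We recall Koenigs' theorem~\cite[Section 8]{Milnor}: a holomorphic map is locally
conjugate to its linear part at a fixed point whose multiplier has modulus different
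from $0$ and $1$. At the repelling point $w_*$ it yields a function $L$ with
\begin{equation}\label{poincare}
L(\mu\theta_1)=\psi(L(\theta_1)),\qquad L(0)=w_*,\qquad L'(0)=-c,
\end{equation}
and~\eqref{poincare} extends $L$ to an entire function. Its graph is invariant
for~\eqref{K1} on $\{h=0\}$.

\begin{proposition}\label{prop:K1}
The functions $L_n(\theta_1)=w_n(\mu^{-n}\theta_1)$ converge to $L$ uniformly on compact
subsets of $\{\Re\theta_1\ge0\}$. Moreover, $|L(\rmi\tau)|<w_*$ for all real $\tau\ne0$.
\end{proposition}

\begin{proof}
Let $E(T)=\limsup_n\sup|L_n-L|$, with the supremum taken over $|\theta_1|\le T$,
$\Re\theta_1\ge0$. On this half-plane $|w_n'|\le|w_n'(0)|$ and $|w_n''|\le w_n''(0)$.
Lemma~\ref{lem:moments} and Taylor's formula therefore give $E(T)\le CT^2$ for $T\le1$.
If $T_0$ is small and $n$ is large, the values of $L_n$ and $L$ for $|\theta_1|\le T_0$
lie in a disc around $w_*$ on which $|\psi'|\le\mu^{3/2}$. By~\eqref{K1},
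\begin{equation}\label{Lstep}
L_{n+1}(\mu\theta_1)=\psi(L_n(\theta_1))+o(1)
\end{equation}
uniformly for bounded $\theta_1$. So $E(\mu T)\le\mu^{3/2}E(T)$ for $T\le T_0$. It
follows that $E(T_0)\le C\mu^{3j/2}\mu^{-2j}$ for all $j$, and hence $E(T_0)=0$.
By~\eqref{Lstep}, $E(T)=0$ implies $E(\mu T)=0$. This proves the convergence.

From~\eqref{disc} we get $|L(\rmi\tau)|\le w_*$. If equality holds for some $\tau\neq0$,
then~\eqref{strict} and~\eqref{poincare} give $L(\rmi\tau\mu^{-j})=w_*$ for all $j\ge1$.
This contradicts $L'(0)\ne0$.
\end{proof}

The quotient $(1+L)/(1+w_*)$ is, up to scaling, the Laplace transform of the martingale
limit of a Galton--Watson process in which an individual has $m$ children with
probability $1/\hat\sigma$ and none otherwise. We do not need this fact, but it explains
the next steps. They adapt the local limit theorem of Dubuc and Seneta~\cite{DuSe} and
the analysis of small values in~\cite{Dubuc,BB,FW} to a recursion with a drift and a
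boundary.

\subsection{Dynamics in the exit chart $K_2$}\label{sec:K2}

A trajectory which has left the repelling point is drawn to $w=0$ at the linear rate.

\begin{lemma}\label{lem:contract}
For $\eta\in(0,w_*)$ there are $\epsilon_\eta,C_\eta>0$ with the following property. If
$x_n,\epsilon_n\ge0$ satisfy $x_{n+1}\le\psi(x_n)+\epsilon_n$ for $n\ge j$, and if
$x_j\le w_*-\eta$ and $\sum_{n\ge j}\epsilon_n\le\epsilon_\eta$, then
\[
x_n\le C_\eta\Bigl(\lambda^{n-j}+\sum_{i=j}^{n-1}\lambda^{n-1-i}\epsilon_i\Bigr),
\qquad n\ge j.
\]
\end{lemma}

\begin{proof}
By strict convexity there is $\rho<1$ with $\psi(x)\le\rho x$ on $[0,w_*-\eta]$. With
$\epsilon_\eta=(1-\rho)(w_*-\eta)$, the sequence stays in this interval and
$\sum_{n\ge j}x_n\le(w_*+\epsilon_\eta)/(1-\rho)$. We also have
$x_{n+1}\le\lambda(1+Cx_n)x_n+\epsilon_n$. The product of the factors $1+Cx_n$ is
bounded, so iteration gives the claim.
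\end{proof}

\begin{proposition}\label{prop:K2}
For all $n\ge0$ and $t\in[-\pi,\pi]$ we have
$|w_n(\rmi t)|\le C(1+\mu^n|t|)^{-\gamma_1}$.
\end{proposition}

\begin{proof}
By~\eqref{K2}, Lemma~\ref{lem:contract} applies to $x_n=|w_n(\rmi t)|$ with
$\epsilon_n=C\lambda_1^n$. Thus, for given $\eta$ and all sufficiently large $j$,
\begin{equation}\label{exit}
|w_j(\rmi t)|\le w_*-\eta\quad\Longrightarrow\quad
|w_n(\rmi t)|\le C\lambda_1^{n-j}\quad\text{for all }n\ge j .
\end{equation}

We first treat the trajectories which arrive from $K_1$. By Proposition~\ref{prop:K1}
there is $\eta>0$ with $|L(\rmi\tau)|\le w_*-2\eta$ for $1\le|\tau|\le\mu$. For
$0<|t|\le t_0$ choose $j$ with $1\le\mu^j|t|<\mu$. If $t_0$ is small, then $j$ is large
and $|w_j(\rmi t)|=|L_j(\rmi\mu^jt)|\le w_*-\eta$. For $n\ge j$ the claim now follows
from~\eqref{exit}, since $\lambda_1=\mu^{-\gamma_1}$. For $n<j$, and for $t=0$, it follows
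from~\eqref{disc}.

Now let $t_0\le|t|\le\pi$. The map $T_t(w)=\rme^{\rmi t}\psi(w)$ sends the disc
$\{|w|\le w_*\}$ into itself. If $|T_t(T_t(w))|=w_*$ for a point of this disc,
then~\eqref{strict} gives first $T_t(w)=w_*$ and then $w=w_*$. This is impossible, as
$\rme^{\rmi t}\neq1$. By compactness there is $\eta'>0$ such that
$|T_t\circ T_t|\le w_*-2\eta'$ on the disc, uniformly in $t$. By~\eqref{disc}
and~\eqref{K2}, we get $|w_j(\rmi t)|\le w_*-\eta'$ for all large $j$, again uniformly in
$t$. Applying~\eqref{exit} with one such $j$ gives $|w_n(\rmi t)|\le C\lambda_1^n$, which
is the claim.
\end{proof}

The bound is integrable because $\gamma_1>1$. The two charts together thus give a local
limit theorem. Convolutions of functions are taken on $[0,\infty)$.

\begin{proposition}\label{prop:LLT}
There is a bounded, uniformly continuous function $u:[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{LLT}
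\sup_{k\ge1}\bigl|\mu^na_n(k)-u(k\mu^{-n})\bigr|\to0 .
\end{equation}
Moreover, $a_n(k)\le C_0\mu^{-n}$ for some $C_0$ and all $n\ge0$, $k\ge1$, and
\begin{equation}\label{ueq}
\int_0^\infty u(x)\rme^{-\theta x}\,\rmd x=L(\theta)\quad(\theta>0),\qquad
\frac1\mu\,u\Bigl(\frac x\mu\Bigr)=\frac1\sigma\sum_{r=1}^m\binom mr u^{*r}(x).
\end{equation}
\end{proposition}

\begin{proof}
For $k\ge1$, Fourier inversion gives
\[
\mu^na_n(k)=\frac1{2\pi}\int_{|\tau|\le\pi\mu^n}L_n(\rmi\tau)\,
\rme^{\rmi\tau k\mu^{-n}}\,\rmd\tau .
\]
By Proposition~\ref{prop:K2}, $|L_n(\rmi\tau)|\le C(1+|\tau|)^{-\gamma_1}$ on the domain
of integration. This yields $C_0$. By Proposition~\ref{prop:K1} and dominated
convergence, it also yields~\eqref{LLT} with
$u(x)=\frac1{2\pi}\int_{\mathbb R}L(\rmi\tau)\rme^{\rmi\tau x}\rmd\tau$. This function is
bounded and uniformly continuous, and it is non-negative by~\eqref{LLT}. The first
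identity in~\eqref{ueq} is the limit of the Riemann sums
$L_n(\theta)=q_n-1+\sum_ka_n(k)\rme^{-\theta k\mu^{-n}}$. The second follows
from~\eqref{poincare}, since both sides are continuous and have the same Laplace
transform.
\end{proof}

\subsection{Transport to the origin}\label{sec:transport}

Proposition~\ref{prop:LLT} describes values of order $\mu^n$, whereas survival is decided
by values of order one. The two are linked by the recursion
\begin{equation}\label{reca}
a_{n+1}(k)=\lambda q_n^{m-1}a_n(k+1)+\frac1\sigma\sum_{r=2}^m\binom mr
q_n^{m-r}a_n^{*r}(k+1),\qquad k\ge1,
\end{equation}
which is~\eqref{rec} sorted by the number $r$ of non-zero summands. The first term moves
mass along the lines $n+k=\mathrm{const}$. We show that the other terms are negligible
once $\mu^n$ is much larger than $n+k$. Write $Q_{j,n}=\prod_{i=j}^{n-1}q_i^{m-1}$. By
Lemma~\ref{lem:forcing}, $Q_{j,n}\to1$ as $j\to\infty$, uniformly in $n\ge j$.

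\begin{lemma}\label{lem:transport}
There is $x_0>0$ such that the following holds for all $n\ge0$, $k\ge1$ and $\ell=n+k$.
We have
\begin{equation}\label{upper}
a_n(k)\le C\lambda^n\ell^{\gamma-1}.
\end{equation}
If $0\le j\le n$ and $x=\ell\mu^{-j}\le x_0$, then
\begin{equation}\label{transport}
\Bigl|\frac{a_n(k)}{\lambda^n\ell^{\gamma-1}}
-Q_{j,n}\,x^{1-\gamma}\mu^ja_j(\ell-j)\Bigr|\le Cx^\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Take $x_0=\min\{1/2,\,w_*/(2C_0)\}$. If $\ell\mu^{-n}>x_0$, then~\eqref{upper} follows
from $a_n(k)\le C_0\mu^{-n}=C_0\lambda^n\mu^{n(\gamma-1)}$, and~\eqref{transport} is
void. Otherwise let $j_0\le n$ be minimal with $\ell\mu^{-j_0}\le x_0$, so that
$\ell\mu^{-j_0}>x_0/\mu$. For $i\le n$ put
\[
S_i=\ell\max_{1\le l\le\ell-i}a_i(l).
\]
An integer $l\le\ell-i$ has at most $\ell^{r-1}$ compositions into $r$ positive parts, so
$a_i^{*r}(l)\le S_i^r/\ell$. By~\eqref{reca}, $S_{i+1}\le\psi(S_i)$ for $i<n$. Since
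$S_{j_0}\le C_0x_0\le w_*/2$, Lemma~\ref{lem:contract} with $\epsilon_i=0$ gives
\[
S_i\le C\lambda^{i-j_0}\le C\lambda^i\ell^\gamma,\qquad j_0\le i\le n .
\]
For $i=n$ this proves~\eqref{upper}. The numbers $S_i$ with $i\ge j_0$ are bounded by $w_*$,
so~\eqref{reca} also shows that
\[
0\le a_{i+1}(\ell-i-1)-\lambda q_i^{m-1}a_i(\ell-i)\le CS_i^2/\ell
\le C\lambda^{2i}\ell^{2\gamma-1}.
\]
Iterating this from $i=j\ge j_0$ to $i=n-1$, we find
\[
\bigl|\lambda^{-n}a_n(k)-Q_{j,n}\lambda^{-j}a_j(\ell-j)\bigr|\le C\lambda^j\ell^{2\gamma-1}.
\]
Division by $\ell^{\gamma-1}$ gives~\eqref{transport}, because $\lambda=\mu^{-\gamma}$.
\end{proof}

We can now construct the periodic factor. The proof that it is not constant is a version
of the classical obstruction to embedding a polynomial in a flow, cf.~\cite{KM}.

\begin{lemma}\label{lem:V}
Let $v(x)=x^{1-\gamma}u(x)$. The limit $V(x)=\lim_{i\to\infty}v(x\mu^{-i})$ exists for all
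$x>0$. It is continuous, positive and non-constant, and it satisfies $V(\mu x)=V(x)$ and
\begin{equation}\label{Vv}
|V(x)-v(x)|\le Cx^\gamma,\qquad 0<x\le x_0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in(0,x_0]$ and $i\ge0$. Apply~\eqref{transport} with $\ell=\lfloor x\mu^j\rfloor$
and $n=j+i$, and let $j\to\infty$. By~\eqref{LLT} we obtain
$|v(x\mu^{-i})-v(x)|\le Cx^\gamma$. Hence the limit exists locally uniformly on
$(0,\infty)$. Continuity, periodicity and~\eqref{Vv} follow.

The term $r=1$ in~\eqref{ueq} gives $v(x/\mu)\ge v(x)$, so $V\ge v$. The open set
$\mathcal C=\{V>0\}$ is therefore non-empty. If $x,x'\in\mathcal C$, then $u$ is positive
at $x\mu^{-i}$ and $x'\mu^{-i}$ for large $i$. The term $r=2$ in~\eqref{ueq} shows that $u$
is positive at $(x+x')\mu^{-i-1}$, so $x+x'\in\mathcal C$. An open, non-empty subset of
$(0,\infty)$ which is closed under addition contains a half-line. By periodicity,
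$\mathcal C=(0,\infty)$.

Suppose that $V$ equals a constant $V_0$. Then $u(x)\sim V_0x^{\gamma-1}$ as $x\downarrow0$,
and~\eqref{ueq} gives $L(\theta)\sim C_1\theta^{-\gamma}$ as $\theta\to+\infty$, with
$C_1=V_0\Gamma(\gamma)$. By Koenigs' theorem there is a holomorphic $\Phi$ near $0$ with
$\Phi(0)=0$, $\Phi'(0)=1$ and $\Phi\circ\psi=\lambda\Phi$. For large real $\theta$,
\[
\Phi(L(\theta))=\lim_{n\to\infty}\lambda^{-n}\Phi(L(\mu^n\theta))=C_1\theta^{-\gamma}.
\]
Thus $L(\rme^\zeta)=\Phi^{-1}(C_1\rme^{-\gamma\zeta})$ for large real $\zeta$. Both sides are
holomorphic on a half-plane $\{\Re\zeta>\zeta_0\}$, so they agree there. Hence the entire
function $L$ tends to $0$ at infinity, and it vanishes by Liouville's theorem. This
contradicts $L(0)=w_*>0$.
\end{proof}

\subsection{Connecting the charts and proof of the theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
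For $s>1$ we have $\PP(X_n>0)\le\EE X_n\le(G_n(s)-1)/(s-1)$. If $\sigma>m$, we apply (P1)
and let $s\uparrow\sigma$. If $\sigma=m$, we take $s=m$ and use Lemma~\ref{lem:forcing}. In
both cases $\limsup(\EE X_n)^{1/n}\le\lambda$. Together with Lemma~\ref{lem:lower}, this
proves (T1).

For (T2) we straighten the reflection near $s=m$. The expansion
\[
m^bU(m\rme^\theta)=1-\frac1m-\frac b2\theta^2+\frac{b(1+2b)}6\theta^3+\mathcal O(\theta^4)
\]
shows that there is an analytic function
$\vartheta(z)=z+\frac{1+2b}6z^2+\mathcal O(z^3)$ with
$m^bU(m\rme^{\vartheta(z)})=1-\frac1m-\frac b2z^2$. For small $z>0$, the reflection of
$s=m\rme^{\vartheta(z)}$ is $m\rme^{\vartheta(-z)}$. Put
$\nu_j=\EE[(X_0-b)^jm^{X_0}]$, so that $m^bZ_0(m\rme^\theta)=\sum_j\nu_j\theta^j/j!$ near
$\theta=0$. Taking the odd part in $z$ gives
\[
\frac{m^b\Delta(s)}{2z}=\nu_1+\frac{\nu_3+(1+2b)\nu_2+\mathcal O(|\nu_1|)}6\,z^2+\mathcal O(z^4).
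\]
The left-hand side is analytic in $z^2$ and affine in $p$, and $\nu_1=b(p/p_c-1)$. At $p=p_c$
we have $\nu_1=0$, and therefore
\[
\nu_3+(1+2b)\nu_2=\nu_3+(1+2b)\nu_2+b(1+b)\nu_1
=\EE\bigl[X_0(X_0+1)(X_0-b)m^{X_0}\bigr]=bp_c\Lambda>0 .
\]
We now use the weights of the transcritical blow-up~\cite{KS,EK} and set $z=r\bar z$,
$p_c-p=r^2$. After division by $br^2$, the equation $\Delta(s)=0$ becomes
\[
-\frac1{p_c}+\frac{p_c\Lambda}6\,\bar z^2+\mathcal O(r^2)=0 .
\]
By the implicit function theorem it has a solution
$\bar z=p_c^{-1}\sqrt{6/\Lambda}+\mathcal O(r^2)$. By Proposition~\ref{prop:tri}, the
corresponding zero of $\Delta$ is $\sigma$. So $\sigma<R$ for small $r$, and
$\log(1/\lambda)=\vartheta(r\bar z)=r\bar z+\mathcal O(r^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We start with (T3). The inequality $\gamma>1$ and the properties of $V$ have been shown
above. Let $n\to\infty$ and let $k=k(n)\ge1$ satisfy $k\mu^{-n}\to0$. Put $\ell=n+k$, fix
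$\eta\in(0,x_0]$, and choose $j$ such that $x=\ell\mu^{-j}\in(\eta/\mu,\eta]$. Then
$j\to\infty$, and $j\le n$ for large $n$. By~\eqref{LLT} and uniform continuity,
$\mu^ja_j(\ell-j)=u(x)+o(1)$. Since $V(x)=V(\ell)$, the estimates~\eqref{transport}
and~\eqref{Vv} give
\[
\limsup_{n\to\infty}\Bigl|\frac{a_n(k)}{\lambda^n\ell^{\gamma-1}}-V(\ell)\Bigr|\le C\eta^\gamma .
\]
Here $\eta$ and the sequence $k(n)$ are arbitrary, and $\inf V>0$. This proves~\eqref{local}
with the stated uniformity. For fixed $k$ we have $V(n+k)/V(n)\to1$, because $V(\rme^t)$ is
continuous and periodic in $t$. By~\eqref{upper},
$\PP(X_n=k)\le C\lambda^nn^{\gamma-1}(1+k)^{\gamma-1}\sigma^{-k}$ for $n\ge1$. We may
therefore sum over $k$ by dominated convergence. This gives~\eqref{survival} and the
conditional limit.

The proof of (T4) is a single-big-jump argument in the spirit of~\cite{CNW}. We keep the
notation $a_n(k)=\sigma^k\PP(X_n=k)$, now with $\sigma=R$, so that~\eqref{reca} still holds.
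The numbers $A_n=\sum_ka_n(k)=G_n(R)-q_n$ are summable by Lemma~\ref{lem:forcing} and (P1).
In particular, $\Theta<\infty$. Let $g$ be a positive sequence which agrees with $a_0$ for
large $k$, and put $N_n=\sup_ka_n(k)/g(n+k)$.

By the uniform convergence theorem for regular variation~\cite[Section 1.5]{BGT}, we have
$g(l')\le Cg(l)$ whenever $l/m\le l'\le l$. In every composition of $l$ into $r\le m$ parts,
some part is at least $l/m$. Hence $a_n^{*r}(l)\le CA_n^{r-1}N_n\,g(n+l)$,
and~\eqref{reca} gives
\[
0\le a_{n+1}(k)-\lambda q_n^{m-1}a_n(k+1)\le CA_nN_n\,g(n+1+k).
\]
It follows that $N_n\le C\lambda^n$. By iteration, for $j\le n$ and $\ell=n+k$,
\begin{equation}\label{bigjump}
\bigl|\lambda^{-n}a_n(k)-Q_{j,n}\lambda^{-j}a_j(\ell-j)\bigr|\le Cg(\ell)\sum_{i\ge j}A_i .
\end{equation}
If $a_j(l)/g(l)$ has a positive limit as $l\to\infty$, then
$a_j^{*r}(l)\sim rA_j^{r-1}a_j(l)$. To see this, split each convolution at $l/2$ and use
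dominated convergence. By~\eqref{reca}, $a_{j+1}(l)\sim\lambda G_j(R)^{m-1}a_j(l)$. Induction
shows that $\lambda^{-j}a_j(l)/g(l)\to\prod_{i<j}G_i(R)^{m-1}$ for every fixed $j$. Letting
first $n\to\infty$ and then $j\to\infty$ in~\eqref{bigjump}, we obtain
$a_n(k)\sim\Theta\lambda^ng(n+k)$ uniformly in $k$, which is the claim. Finally, if $R=m$, then
$\sum_kka_n(k)\le C\sum_{l>n}l\,g(l)\to0$. Hence $\delta_n\to-1$, and Lemma~\ref{lem:forcing}
gives $\Theta=1/|\delta_0|$.
\end{proof}

\section{Summary and Outlook}\label{sec:outlook}

We have treated the Derrida--Retaux recursion as a discretized transcritical singularity. Its
reflection symmetry reduces the location of the canard to the equation $\Delta(s)=0$, which
involves only the initial law. This gives the decay rate in the whole subcritical phase, and it
sharpens Theorem~\ref{thm:CHS} to an asymptotic formula with an explicit constant. The blow-up at
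the canard shows that the survival probability is not a pure exponential when $\sigma<R$. The
exponent $\gamma$ measures the mismatch between the two multipliers of the discrete map. In the
setting of (T2), the expansion of $\vartheta$ gives
\[
\gamma-1\sim\frac{m+1}{3(m-1)}\,\log\frac1\lambda,\qquad p\uparrow p_c ,
\]
so the correction disappears in the continuum limit.

Several questions are left open. If $\sigma=R$ and the hypotheses of (T4) fail, we obtain only
the exponential rate. The constants in the proof of (T3) are not uniform as $p\uparrow p_c$, so we
make no statement about the crossover to the critical regime. Finally, the
identity~\eqref{reflect} uses both that $X_0$ is integer-valued and that $m$ is deterministic. For
real-valued laws, or on Galton--Watson trees, even the critical manifold is not known
explicitly~\cite{DS}. We expect that a canard still determines the rate in these models, but
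locating it will require a substitute for the symmetry.

\end{document}
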